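\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ind}{\operatorname{ind}}
\newcommand{\cdim}{\operatorname{cdim}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\cha}{\operatorname{char}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\gPGL}{\operatorname{\mathbf{PGL}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\rat}{\dashrightarrow}
\newcommand{\ten}{\otimes}

\title[Canonical dimension in composite degree]{Canonical dimension of flag varieties of generic division algebras of composite degree}
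\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a central division algebra of degree $n$, let $X$ be the variety of flags of right ideals of $A$ of reduced dimensions $d_1<\cdots<d_l$, and put $d=\gcd(n,d_1,\ldots,d_l)$. The canonical $p$-dimensions of $X$ are known from work of Mathews and Karpenko. They determine the canonical dimension of $X$ when $n/d$ is a prime power. We treat composite $n/d$, for $A$ a generic division algebra of any exponent, or a product of generic symbols of prime degree, in characteristic zero. We prove that the canonical dimension of $X$ is the sum of its canonical $p$-dimensions if $n/d$ has two prime divisors, or if $n/d$ has two odd prime divisors and $4\nmid n$. For arbitrary $n$ and $d$, it is at least the sum of the two largest canonical $p$-dimensions, plus a positive term for each further prime divisor of $n/d$.
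\end{abstract}

\maketitle

\section{Canonical dimension}

This section fixes terminology and describes canonical dimension in terms of subfields, the form in which it will be used. Varieties are geometrically integral.

Let $X$ be a smooth complete variety over a field $F$. An extension $K/F$ \emph{splits} $X$ if $X$ has a $K$-point.

\begin{dfn}[\cite{BR05,KM06}]
The \emph{canonical dimension} $\cdim(X)$ is the smallest transcendence degree over $F$ of a subfield of $F(X)$ which contains $F$ and splits $X$. For a prime $p$, the \emph{canonical $p$-dimension} $\cdim_p(X)$ is obtained by also allowing subfields of finite extensions of $F(X)$ of degree prime to $p$. We call $X$ \emph{incompressible} if $\cdim(X)=\dim(X)$, and \emph{$p$-incompressible} if $\cdim_p(X)=\dim(X)$.
\end{dfn}

Thus $X$ is incompressible exactly when every rational map $X\rat X$ is dominant. One has $\cdim_p(X)\leq\cdim(X)$. Canonical dimension is subadditive on products and cannot grow under extension of the base field. The next two lemmas are standard; compare \cite{Me13} for the first and \cite{BRV18,RS22} for the second.

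\begin{lemma}\label{subfield}
Every splitting field $K/F$ of $X$ contains a splitting field $K'/F$ with $\trdeg_FK'\leq\cdim(X)$.
\end{lemma}

\begin{proof}
There is a rational map from $X$ to a closed subscheme $Y\subset X$ of dimension $\cdim(X)$. As $X$ is smooth and $Y$ is complete, Nishimura's lemma gives a $K$-point of $Y$. Take for $K'$ the residue field of its image in $Y$.
\end{proof}

In particular $\cdim(X)$ depends only on the class of splitting fields of $X$. We write $X\sim Y$ if these classes agree for $X$ and $Y$.

Let $v$ be a valuation on an extension $K$ of $F$, with residue fields $\bar F\subset\bar K$. We will often use the inequality \cite[VI, \S10.3, Cor.~1]{Bo}
\begin{equation}\label{abh}
\trdeg_FK\;\geq\;\trdeg_{\bar F}\bar K+\dim_\Q\bigl(v(K^\times)/v(F^\times)\bigr)\ten\Q .
\end{equation}

\begin{lemma}\label{special}
Let $R$ be a regular local ring with fraction field $F$ and residue field $\kappa$, and let $\cX$ be a smooth proper $R$-scheme with geometrically integral fibers. Then $\cdim(\cX_\kappa)\leq\cdim(\cX_F)$. Consequently, adjoining indeterminates to the base field does not change canonical dimension.
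\end{lemma}

\begin{proof}
By induction on $\dim R$, we may assume that $R$ is a discrete valuation ring. The closed fiber then defines a valuation on $F(\cX_F)$ with residue field $\kappa(\cX_\kappa)$. If a subfield $K'\subset F(\cX_F)$ splits $\cX_F$, then its residue field splits $\cX_\kappa$ by properness, and (\ref{abh}) applies. For the last assertion, take a constant family over the local ring of an affine space at the origin.
\end{proof}

\section{Reductions}\label{red}

Let $A$ be a central division algebra of degree $n$. For $1\leq d_1<\cdots<d_l<n$, denote by $X_{d_1,\ldots,d_l}(A)$ the variety of flags of right ideals of these reduced dimensions. The following notation is kept throughout.
\begin{itemize}
\item $d=\gcd(n,d_1,\ldots,d_l)$;
\item $p_1,\ldots,p_r$ are the prime divisors of $n/d$, listed in any order;
\item $q_j$ and $e_j$ are the largest powers of $p_j$ dividing $n$ and $d$, so that $e_j<q_j$;
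\item $A_j$ is the $p_j$-primary component of $A$, a division algebra of degree $q_j$.
\end{itemize}
A field $K$ splits the flag variety if and only if $\ind A_K$ divides $d$. This gives the equivalences \cite[Prop.~2.2 and 2.3]{Ma09}
\begin{equation}\label{equiv}
X_{d_1,\ldots,d_l}(A)\sim X_d(A)\sim X_{e_1}(A_1)\times\cdots\times X_{e_r}(A_r),
\end{equation}
and with them the upper bound
\begin{equation}\label{upper}
\cdim(X_{d_1,\ldots,d_l}(A))\leq\sum_{j=1}^re_j(q_j-e_j).
\end{equation}

We look for matching lower bounds for two kinds of algebras. Let $p$ be a prime. Over a field of characteristic different from $p$, with a chosen primitive $p$-th root of unity $\zeta$, the symbol $(x,y)_p$ is the algebra with generators $\xi,\theta$ and relations
$$\xi^p=x,\qquad \theta^p=y,\qquad \xi\theta=\zeta\theta\xi.$$
In characteristic $p$ the same notation refers to the relations
$$\xi^p=x,\qquad \theta^p-\theta=y,\qquad \xi\theta=(\theta+1)\xi.$$

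\begin{dfn}
Let $k$ be a field.

(a) Write $n=\pi_1\cdots\pi_N$ as a product of primes, with repetitions. Suppose that $k$ contains a primitive $\pi_i$-th root of unity whenever $\pi_i\neq\cha k$. With indeterminates $x_i,y_i$, we put
$$T_n(k):=(x_1,y_1)_{\pi_1}\ten\cdots\ten(x_N,y_N)_{\pi_N},$$
an algebra over $k(x_1,y_1,\ldots,x_N,y_N)$.

(b) Let $m$ be a divisor of $n$ with the same prime factors as $n$. Let $U$ be the division algebra generated over $k$ by two generic $n\times n$ matrices. The \emph{generic division algebra $U_{n,m}(k)$ of degree $n$ and exponent $m$} is the scalar extension of $U$ to the function field of the Severi-Brauer variety of $U^{\ten m}$.
\end{dfn}

The algebra $T_n(k)$ is a central localization of an iterated skew polynomial ring, hence a division algebra. So is $U_{n,m}(k)$, because it specializes to $T_n(\bar k)$, as the next proof shows. Here $\bar k$ is an algebraic closure of $k$.

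\begin{proposition}\label{generic}
$\cdim(X_d(U_{n,m}(k)))\geq\cdim(X_d(T_n(\bar k)))$.
\end{proposition}

\begin{proof}
The pairs of matrices which generate $M_n$ form a $\gPGL_n$-torsor over a smooth $k$-variety $B_0$, whose points are the central simple algebras of degree $n$ with a pair of generators \cite{Pr74}. The tautological Azumaya algebra $\mathcal A$ on $B_0$ has generic fiber $U$. Let $B\to B_0$ be the Severi-Brauer scheme of $\mathcal A^{\ten m}$. The algebra $T_n(\bar k)$ has infinite center, so it has a pair of generators, and its $m$-th tensor power is split. It is therefore the pull-back of $\mathcal A$ along a point of $B$. Apply Lemma \ref{special} to the local ring of $B$ at the image of this point, and then extend scalars.
\end{proof}

The next reduction uses the deformation of Artin-Schreier theory to Kummer theory \cite{SOS89}.

\begin{proposition}\label{modp}
Suppose that $\cha k=0$ and that $T_n(k)$ is defined. For each prime divisor $p$ of $n$, there is a field $k_1$ of characteristic $p$ such that
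$$\cdim(X_d(T_n(k)))\geq\cdim(X_d(T_n(k_1))).$$
\end{proposition}

\begin{proof}
A rational self-map of $X_d(T_n(k))$ involves only finitely many elements of $k$, so we may assume that $k$ is finitely generated over $\Q$. Then $k$ has a discrete valuation whose residue field $k_1$ has characteristic $p$.

Put $\lambda=\zeta-1$, where $\zeta$ is the chosen $p$-th root of unity. In each factor of degree $p$, make the substitutions $y_i=1+\lambda^py_i'$ and $\theta_i=1+\lambda\theta_i'$. The relations become
$$\xi_i^p=x_i,\qquad \Phi(\theta_i')=y_i',\qquad \xi_i\theta_i'=(\zeta\theta_i'+1)\xi_i,$$
where $\Phi(t)=\lambda^{-p}((1+\lambda t)^p-1)$. The polynomial $\Phi$ is monic over $\Z[\zeta]$ and congruent to $t^p-t$ modulo $\lambda$.

Let $R$ be the ring of the Gauss extension of our valuation with respect to the new indeterminates (those of the other factors being unchanged). The monomials in the new generators span an $R$-order in $T_n(k)$ whose reduction is $T_n(k_1)$. This order is thus an Azumaya algebra, and Lemma \ref{special} applies to its scheme of right ideals of reduced dimension $d$.
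\end{proof}

\emph{Lower bounds for both kinds of algebras in characteristic zero thus follow from lower bounds for $T_n(k)$ in a characteristic dividing $n$, which we are free to choose.}

\section{Known results for generalized Severi-Brauer varieties}

Let $D$ be a division algebra of degree $q=p^a$, and let $e=p^b$ with $0\leq b<a$. The variety $X_1(D)$ is $p$-incompressible by \cite{K00,BR05}. Mathews \cite[Th.~4.1]{Ma09} proved that $X_e(D)$ is $2$-incompressible when $q=2e$. Karpenko \cite[Th.~4.3]{K13} then proved, over any field and for all $p$, $a$, $b$, that
\begin{equation}\label{karpenko}
\cdim_p(X_e(D))=\cdim(X_e(D))=\dim(X_e(D))=e(q-e).
\end{equation}
It follows that the $j$-th summand in (\ref{upper}) is the canonical $p_j$-dimension of the flag variety, and that
\begin{equation}\label{gap}
\max_j\,e_j(q_j-e_j)\;\leq\;\cdim(X_{d_1,\ldots,d_l}(A))\;\leq\;\sum_je_j(q_j-e_j).
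\end{equation}
This settles the case $r=1$. There are extensions of (\ref{karpenko}) to products and Weil transfers \cite{KR15}, again at a single prime.

For $r\geq2$, no computation of a canonical $p$-dimension can improve the left side of (\ref{gap}). Colliot-Th\'el\`ene, Karpenko and Merkurjev \cite{CKM07} conjectured that the right side is attained when $d=1$. They proved this for $n=6$ in characteristic zero, by means of the classification of geometrically rational surfaces. We know of no published computation with $r\geq2$ in which some $e_j>1$.

The argument below draws on several existing ideas. Reduction modulo $p$ was used to bound essential dimension in characteristic zero by Brosnan, Reichstein and Vistoli \cite{BRV18}. Valuations were applied to the essential dimension of $p$-algebras by McKinnie \cite{Mc17} and Baek \cite{Ba26}; Baek also gains one dimension from the ramification of a character of order prime to $p$. Our degeneration of symbols to a commutative algebra is a form of the semiclassical limit of differential operators in characteristic $p$. The splitting of such algebras along Lagrangian subvarieties is studied in \cite{BMR08,Bi19,Mu21}. To lower the index to $e>1$ we need coisotropic subvarieties instead, and formula (\ref{embed}) imitates their classical description by generating functions. Finally, the proof of Proposition \ref{tame} adapts the fixed point method of Reichstein-Youssin and Koll\'ar-Szab\'o \cite{RY00}.

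\section{Incompressibility of $X_{e_1}(A_1)\times X_{e_2}(A_2)$ for generic $A$}

The smallest case with $r\geq 2$ and some $e_j>1$ is $X_2(A)$ with $\deg A=12$. If $A$ has exponent $6$, this variety is equivalent to the product of an Albert quadric and a Severi-Brauer surface, and (\ref{gap}) leaves the values $4$, $5$ and $6$ open. The following theorem shows that for generic $A$ the value is $6$.

\begin{theorem}\label{main}
Let $A$ be $U_{n,m}(k)$ or $T_n(k)$, and let $X=X_{d_1,\ldots,d_l}(A)$. In the notation of Section \ref{red}, assume that $r\geq2$ and that $\cha k$ is $0$ or $p_1$. Then
\begin{equation}\label{lower}
\cdim(X)\geq e_1(q_1-e_1)+e_2(q_2-e_2)+\sum_{j=3}^r\log_{p_j}(e_jq_j).
\end{equation}
In particular, if $r=2$, or if $r=3$ and $q_3=2$, then $X_{e_1}(A_1)\times\cdots\times X_{e_r}(A_r)$ is incompressible and
$$\cdim(X)=\sum_{j=1}^r\cdim_{p_j}(X)=\sum_{j=1}^re_j(q_j-e_j).$$
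\end{theorem}

For instance, let $\cha k=0$. If $n=2^{a+1}q$ with $q$ a power of an odd prime, then $\cdim(X_{2^a}(A))=4^a+q-1$. We get $\cdim(X_6(A))=4+18$ for $n=36$, and $\cdim(X_{15}(A))=1+18+100$ for $n=450$. Together with (\ref{karpenko}), the theorem gives the canonical dimension of every flag variety of $A$ when $n$ is a product of two prime powers, or twice a product of two odd prime powers.

We will prove the theorem by adding the factors in (\ref{equiv}) one at a time. The two propositions below measure the effect of one new factor on an arbitrary variety. In both of them, $q=p^a$ and $e=p^b$ with $0\leq b<a$, the field $F$ is the center of $T_q(k)$, and $Z$ is any smooth complete variety over $k$.

\begin{proposition}\label{wild}
If $\cha k=p$, then
$$\cdim\bigl(X_e(T_q(k))\times Z_F\bigr)=e(q-e)+\cdim(Z).$$
\end{proposition}

\begin{proposition}\label{tame}
If $k$ contains a primitive $p$-th root of unity, then
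$$\cdim\bigl(X_e(T_q(k))\times Z_F\bigr)\geq a+b+\cdim(Z).$$
\end{proposition}

Let us see how they imply the theorem. By Propositions \ref{generic} and \ref{modp}, we may assume that $A=T_n(k)$ and $\cha k=p_1$. We replace $X$ by the product in (\ref{equiv}). By Lemma \ref{special}, we may discard the indeterminates which occur in none of the $A_j$.

Adjoin to $k$ the indeterminates of $A_2$. Over the resulting field, $X_{e_2}(A_2)$ has canonical dimension $e_2(q_2-e_2)$ by (\ref{karpenko}). For $j=3,\ldots,r$ in turn, adjoin the indeterminates of $A_j$ and apply Proposition \ref{tame}, taking for $Z$ the product formed so far. Each step adds at least $\log_{p_j}(e_jq_j)$. Last, adjoin the indeterminates of $A_1$ and apply Proposition \ref{wild}. This yields (\ref{lower}). If $q_3=2$, then $e_3=1$ and $\log_2(e_3q_3)=1=e_3(q_3-e_3)$. So in the two special cases (\ref{lower}) agrees with (\ref{upper}).

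\medskip

We turn to Proposition \ref{wild}, in which only the lower bound needs proof. By Lemma \ref{special} we may adjoin one more indeterminate $h$. After renaming $h^py_i$ as $y_i$, we are dealing with the algebra
$$T=\bigotimes_{i=1}^a\,(x_i,\,y_i/h^p)_p\quad\text{over}\quad F=\kappa(h),\qquad \kappa=k(x_1,y_1,\ldots,x_a,y_a).$$
Give $F$ the $h$-adic valuation, with residue field $\kappa$. The first step is to show that a drop in the index of $T$ is visible in residue fields.

\begin{lemma}\label{degree}
Let $K/F$ be an extension with a discrete valuation extending that of $F$. Let $M$ be its residue field, and let $\bar x_i,\bar y_i\in M$ be the residues of $x_i,y_i$. If $\ind T_K$ divides $e$, then
$$\bigl[M(\bar x_1^{1/p},\bar y_1^{1/p},\ldots,\bar x_a^{1/p},\bar y_a^{1/p}):M\bigr]\leq eq.$$
\end{lemma}

\begin{proof}
Let $R$ be the valuation ring of $K$. The elements $\xi_i$ and $\eta_i:=h\theta_i$ of $T_K$ satisfy
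$$\xi_i^p=x_i,\qquad \eta_i^p-h^{p-1}\eta_i=y_i,\qquad \xi_i\eta_i=(\eta_i+h)\xi_i.$$
Hence the monomials in them with exponents less than $p$ form a basis of an $R$-order $\Lambda\subset T_K$. Its reduction
$$\bar\Lambda=\Lambda\ten_RM=M[\xi_1,\eta_1,\ldots,\xi_a,\eta_a]/(\xi_i^p-\bar x_i,\ \eta_i^p-\bar y_i)$$
is a commutative local ring, and the field in the statement is its residue field.

Since $\ind T_K$ divides $q-e$, there is a right ideal $I\subset T_K$ of reduced dimension $q-e$, that is, of codimension $eq$. The $R$-module $\Lambda/(I\cap\Lambda)$ is finitely generated and torsion-free, so it is free of rank $eq$. Its reduction is a quotient of $\bar\Lambda$ by a proper ideal and has dimension $eq$ over $M$. Such a quotient surjects onto the residue field of $\bar\Lambda$.
\end{proof}

Next we construct a splitting field of $X_e(T)\times Z_F$ for which this bound is attained. Put $s=a-b\geq1$. Let $\cN$ be the set of pairs $\nu=(\alpha,\beta)$ with $\alpha\in\{0,\ldots,p-1\}^a$ and $\beta\in\{0,\ldots,p-1\}^b$. Let $\cN'$ be the subset where $(\alpha_1,\ldots,\alpha_s)\neq0$. Then
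$$|\cN|=eq,\qquad |\cN'|=(p^s-1)p^{2b}=e(q-e).$$
Consider the rational function field
$$P=k\bigl(x_1,\ldots,x_a,\ w_1,\ldots,w_b,\ g_1,\ldots,g_s,\ (c_\nu)_{\nu\in\cN'}\bigr)$$
in $2a+e(q-e)$ indeterminates. Let $P(Z)$ be the function field of $Z_P$, and give $K:=P(Z)(h)$ the $h$-adic valuation. For $\nu=(\alpha,\beta)\in\cN'$, write $z_\nu=c_\nu^p\,x^\alpha w^\beta$. Define elements of $K$ by
\begin{equation}\label{embed}
\begin{aligned}
y_i&=g_i^p-h^{p-1}g_i+\sum_{\nu\in\cN'}\alpha_i\,z_\nu&&(1\leq i\leq s),\\
y_{s+j}&=w_j+\sum_{\nu\in\cN'}(\alpha_{s+j}+\beta_j)\,z_\nu&&(1\leq j\leq b).
\end{aligned}
\end{equation}
Their residues $\bar y_i\in P$ are obtained by setting $h=0$. The $2a$ elements $x_i,\bar y_i$ are algebraically independent over $k$, as they are so even after all $c_\nu$ are set to zero. Thus (\ref{embed}) makes $K$ an extension of the valued field $F$. On residue fields it identifies $\kappa$ with the subfield of $P$ generated over $k$ by the $x_i$ and $\bar y_i$.

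\begin{lemma}\label{splits}
The field $K$ splits $X_e(T)\times Z_F$.
\end{lemma}

\begin{proof}
It splits $Z$ because it contains $k(Z)$. Write $\langle x,y\rangle$ for the class of $(x,y/h^p)_p$ in $\Br(K)$. By \cite[XIV, \S5]{Se79}, this class is multiplicative in $x$ and additive in $y$, and
$$\langle x,\,g^p-h^{p-1}g\rangle=0,\qquad \langle z,z\rangle=\langle z/h^p,z\rangle=0$$
for all $g\in K$ and $x,z\in K^\times$. Put $u_j=w_j/x_{s+j}$. Expanding $\langle w_j,w_j\rangle$ and $\langle z_\nu,z_\nu\rangle$ in the first argument gives
\begin{align*}
0&=\langle x_{s+j},w_j\rangle+\langle u_j,w_j\rangle,\\
0&=\sum_{i=1}^s\langle x_i,\alpha_iz_\nu\rangle+\sum_{j=1}^b\langle x_{s+j},(\alpha_{s+j}+\beta_j)z_\nu\rangle+\sum_{j=1}^b\langle u_j,\beta_jz_\nu\rangle .
\end{align*}
Adding these identities over all $j$ and all $\nu\in\cN'$, we find
$$[T_K]=\sum_{i=1}^a\langle x_i,y_i\rangle=-\sum_{j=1}^b\Bigl\langle u_j,\ w_j+\sum_{\nu\in\cN'}\beta_jz_\nu\Bigr\rangle.$$
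The right side is a sum of $b$ classes of index dividing $p$. So $\ind T_K$ divides $p^b=e$.
\end{proof}

The central point is that the parameters of this construction can be recovered, up to a finite extension, from any splitting subfield of $K$.

\begin{lemma}\label{recover}
Let $F\subset K'\subset K$ be a field such that $\ind T_{K'}$ divides $e$, and let $M\subset P(Z)$ be its residue field. Then $\trdeg_\kappa(M\cap P)=e(q-e)$.
\end{lemma}

\begin{proof}
Let $S\subset P$ be the localization of the polynomial ring $k(x,w,g)[c_\nu:\nu\in\cN']$ at the ideal generated by the $c_\nu$. Let $\fn$ be its maximal ideal. In an algebraic closure of $P(Z)$, put
$$\xi_i=x_i^{1/p},\qquad \eta_i=\bar y_i^{1/p},\qquad \omega_j=w_j^{1/p}.$$
For $\nu=(\alpha,\beta)\in\cN$, consider the two monomials
$$\mu_\nu=\xi^\alpha\omega^\beta,\qquad \mu'_\nu=\xi^\alpha\,\eta_{s+1}^{\beta_1}\cdots\eta_{s+b}^{\beta_b}.$$
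The $x_i$ and $w_j$ are among the indeterminates generating $P(Z)$ over $k(Z)$. Hence the $\mu_\nu$ are linearly independent over $P(Z)$, and they form an $S$-basis of the ring $S'=S[\xi,\omega]$. Setting $h=0$ in (\ref{embed}) and taking $p$-th roots, we get
\begin{equation}\label{roots}
\begin{aligned}
\eta_i&=g_i+\sum_{\nu\in\cN'}\alpha_i\,c_\nu\mu_\nu&&(1\leq i\leq s),\\
\eta_{s+j}&=\omega_j+\sum_{\nu\in\cN'}(\alpha_{s+j}+\beta_j)\,c_\nu\mu_\nu&&(1\leq j\leq b).
\end{aligned}
\end{equation}
By the second line, $\mu'_\nu\equiv\mu_\nu\pmod{\fn S'}$. Since $S$ is local, the $\mu'_\nu$ form another $S$-basis of $S'$. In particular they too are linearly independent over $P(Z)$. For $i\leq s$, write
$$\eta_i=\sum_{\nu\in\cN}C_{i,\nu}\,\mu'_\nu,\qquad C_{i,\nu}\in S.$$

The field $M(\xi,\eta)$ has degree at most $eq$ over $M$ by Lemma \ref{degree}, and it contains the $eq$ linearly independent elements $\mu'_\nu$. They therefore form an $M$-basis of it. So $\eta_i$ is an $M$-linear combination of the $\mu'_\nu$. By linear independence over $P(Z)$, its coefficients are the $C_{i,\nu}$. We conclude that all $C_{i,\nu}$ lie in $M\cap P$.

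It remains to count. In the first line of (\ref{roots}) we may replace $\mu_\nu$ by $\mu'_\nu$, at the cost of an error in $\fn^2S'$. As $\mu'_0=1$, this shows that
$$C_{i,0}\equiv g_i\pmod{\fn^2},\qquad C_{i,\nu}\equiv\alpha_ic_\nu\pmod{\fn^2}\quad(\nu\in\cN').$$
For each $\nu\in\cN'$, choose $i\leq s$ with $\alpha_i\neq0$ and put $c'_\nu=C_{i,\nu}/\alpha_i$. The $c'_\nu$ form a regular system of parameters of $S$. The $2a$ elements
$$x_1,\ldots,x_a,\qquad \bar y_{s+1},\ldots,\bar y_{s+b},\qquad C_{1,0},\ldots,C_{s,0}$$
of $M\cap S$ reduce modulo $\fn$ to the indeterminates $x,w,g$. Together with the $c'_\nu$ they are algebraically independent over $k$. Indeed, take a nonzero polynomial in all these elements, and let $t$ be the lowest degree in the $c'_\nu$ of its terms. Then its class in $\fn^t/\fn^{t+1}$ is nonzero. Hence $M\cap P$ has the same transcendence degree $2a+e(q-e)$ over $k$ as $P$ does, while $\trdeg_k\kappa=2a$.
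\end{proof}

\begin{proof}[Proof of Proposition \ref{wild}]
By Lemmas \ref{splits} and \ref{subfield}, some field $K'$ with $F\subset K'\subset K$ splits $X_e(T)\times Z_F$ and satisfies $\trdeg_FK'\leq\cdim(X_e(T)\times Z_F)$. Its residue field $M$ splits $Z$, because $Z$ is complete. The composite $PM$ is then a subfield of $P(Z)$ splitting $Z_P$, so
$$\trdeg_{M\cap P}M\geq\trdeg_P(PM)\geq\cdim(Z_P)=\cdim(Z).$$
The last equality holds by Lemma \ref{special}. Now (\ref{abh}) and Lemma \ref{recover} give
\[
\trdeg_FK'\geq\trdeg_\kappa M\geq e(q-e)+\cdim(Z).\qedhere
\]
\end{proof}

For the primes different from the characteristic, the gain comes from value groups.

\begin{proof}[Proof of Proposition \ref{tame}]
Let $\sigma$ be the diagonal operator on $k^p$ with entries $1,\zeta,\ldots,\zeta^{p-1}$, and let $\rho$ be the cyclic shift with $\sigma\rho=\zeta\rho\sigma$. On $V=(k^p)^{\ten a}$, let $\gamma_i$ and $\gamma_{a+i}$ act by $\sigma$ and $\rho$ on the $i$-th factor. Modulo scalars, these $2a$ operators generate a group $G\simeq(\Z/p\Z)^{2a}$. It acts on the Grassmannian $\Gamma$ of $e$-dimensional subspaces of $V$. We need two facts about this action.

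\smallskip
(i) \emph{A subgroup $H\subset G$ fixing a point of $\Gamma$, over any extension of $k$, has order at most $eq$.} Indeed, the monomials in the $\gamma_i$ span $\End(V)$. So the $G$-translates of the fixed subspace span the whole space, and $q\leq e\,[G:H]$.

\smallskip
(ii) \emph{There are subgroups of order $eq$ fixing a $k$-point of $\Gamma$, and their intersection is trivial.} Select $a-b\geq1$ of the tensor factors, and in each of them select either $\sigma$ or $\rho$. The selected operators, together with both operators on each of the other $b$ factors, generate a subgroup of order $p^{a+b}$. It fixes the tensor product of an eigenline in each selected factor with the remaining factors. Every nontrivial element of $G$ is avoided by one such subgroup.

\smallskip
Let $E=k(t_1,\ldots,t_{2a})$, where $t_i^p=x_i$ and $t_{a+i}^p=y_i$. The group $G$ acts on $\End(V)$ by conjugation, and the $\gamma_i$ are eigenvectors for a basis of its characters. Let $G$ act on the $t_i$ by the inverse characters. Then $E/F$ is Galois with group $G$. The elements $\gamma_i\ten t_i$ are invariant and satisfy the defining relations of $T_q(k)$, so $T_q(k)=(\End(V)\ten_kE)^G$.

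Put $\Omega=k(\Gamma\times Z)$, with $G$ acting trivially on $Z$. By Galois descent, the function field of $X_e(T_q(k))\times Z_F$ is $\Omega(t_1,\ldots,t_{2a})^G$. Let $K'$ be a splitting subfield of this field. Then $K'E=K'\ten_FE$ splits $Z$, and there is a $G$-equivariant morphism $\Spec K'E\to\Gamma$.

The lexicographic valuation on $\Omega(t_1,\ldots,t_{2a})$ in the variables $t_i$, trivial on $\Omega$, is $G$-invariant. Its residue field is $\Omega$, and the residue field of $E$ is $k$. Let $M\subset\Omega$ be the residue field of $K'E$. It is $G$-stable, and $\trdeg_kM\leq\trdeg_FK'$ by (\ref{abh}). By the valuative criterion of properness, $M$ splits $Z$ and there is a $G$-equivariant morphism $\Spec M\to\Gamma$. We have to show that $\trdeg_kM\geq a+b+\cdim(Z)$.

Let $H$ be a subgroup as in (ii), fixing a subspace $V'\subset V$. By Maschke's theorem, $V'$ has an $H$-stable complement $V''$. The group $H$ acts linearly on the chart $\Hom(V',V'')$ of $\Gamma$, and we choose coordinates there which are eigenvectors. The lexicographic valuation $v$ in these coordinates is an $H$-invariant valuation on $\Omega$, trivial on $k(Z)$, with residue field $k(Z)$. Thus $H$ acts trivially on the residue field $\bar M\subset k(Z)$ of $v|_M$.

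Let $G_0$ be the kernel of the action of $G$ on $M$. The group $G_0H$ preserves $v|_M$ and acts trivially on $\bar M$. So it fixes the $\bar M$-point of $\Gamma$ obtained by specializing $\Spec M\to\Gamma$. By (i) we have $G_0\subset H$. As this holds for every $H$ in (ii), the group $G_0$ is trivial.

Now fix one such $H$. Since it acts faithfully on $M$, Kummer theory provides eigenvectors $f_1,\ldots,f_{a+b}\in M^\times$ for a basis of the characters of $H$. The values $v(f_i)$ are linearly independent over $\Z$. Otherwise, the value group being torsion-free, some product $\prod f_i^{n_i}$ with $\gcd(n_1,\ldots,n_{a+b})=1$ would be a unit, and $H$ would act on its residue by a nontrivial character. Finally, $\bar M$ is a subfield of $k(Z)$ which splits $Z$, by completeness. From (\ref{abh}) we obtain
\[
\trdeg_kM\geq a+b+\trdeg_k\bar M\geq a+b+\cdim(Z).\qedhere
\]
\end{proof}

Both propositions are now established, and Theorem \ref{main} with them.

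\begin{remark}
The theorem does not show that (\ref{upper}) is an equality for generic algebras of every degree. In characteristic zero it covers all flag varieties with $n<60$. For $n=60$ two cases remain: $\cdim(X_1(A))$ is $8$ or $9$, and $\cdim(X_2(A))$ is $9$ or $10$. The limitation is that Proposition \ref{wild} serves for one prime only, the characteristic, and (\ref{karpenko}) for one more. If $\cha k$ is positive and prime to $n/d$, the same argument without its last step gives just
$$\cdim(X)\geq e_1(q_1-e_1)+\sum_{j=2}^r\log_{p_j}(e_jq_j).$$
This still exceeds every canonical $p$-dimension of $X$, since $p_1$ can be chosen freely, and it is sharp when $r=2$ and $q_2=2$. By Propositions \ref{generic}, \ref{modp} and \ref{wild}, equality in (\ref{upper}) for $r$ primes in characteristic zero would follow from equality for the remaining $r-1$ primes, for products of generic symbols over all fields of characteristic $p_1$.
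\end{remark}

\end{document}
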